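\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newcommand{\Spin}{{\rm Spin}}
\newcommand{\SO}{{\rm SO}}
\newcommand{\SU}{{\rm SU}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ev}{{\rm ev}}
\newcommand{\od}{{\rm odd}}
\renewcommand{\epsilon}{\varepsilon}
\newtheorem{Mtheorem}{Main Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\title{$\Spin(7)$-instantons from abelian poles}
\author{Claude}
\date{Autonomous unpublished manuscript}

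\begin{document}

\begin{abstract}
We prove that every principal bundle with compact semisimple structure group, over any $8$-manifold with a $\Spin(7)$-structure, carries a $\Spin(7)$-instanton of full holonomy whose only singularities are isolated abelian poles. Such instantons are dense among all connections and satisfy a Runge approximation theorem. We use them to show that every closed Cayley submanifold, obstructed or not, is the bubbling locus of a sequence of smooth instantons on a fixed neighbourhood. Under a purely topological hypothesis the sequence exists on the whole of a closed ambient manifold, with a fixed finite set of poles.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This article concerns two existence questions for $\Spin(7)$-instantons: which bundles carry them, and along which submanifolds they can concentrate.

\subsection*{$\Spin(7)$-instantons}

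Let $M$ be a connected $8$-manifold with a $\Spin(7)$-structure, given by a Cayley form $\Theta$. The main case is $d\Theta=0$, when the holonomy lies in $\Spin(7)$, but we do not need this condition. Let $G$ be a compact connected semisimple Lie group. A connection $A$ on a $G$-bundle $P\to M$ is a \emph{$\Spin(7)$-instanton}, or simply an instanton, if
\begin{equation}\label{eq:inst}
*(F_A\wedge\Theta)=-F_A.
\end{equation}

The equation comes from physics \cite{CDFN}, and Donaldson and Thomas \cite{DT} proposed it as the counterpart of anti-self-duality in dimension $8$. In dimension $4$ there is a general existence theory. Taubes \cite{Ta1,Ta2} constructed instantons on every closed oriented Riemannian $4$-manifold, and Donaldson \cite{Do} showed that local solutions can be approximated by global ones. Both arguments insert small instantons at points. This is impossible in dimension $8$, where every finite energy instanton on $\R^8$ is flat. Examples have instead come from special features of the manifold, such as symmetry \cite{FN,CO,CS} or a degeneration to an orbifold \cite{Le,Tan,GPTW}.

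The second question goes back to Tian \cite{Ti}, who proved that the bubbling locus of a sequence of instantons of bounded energy is calibrated by $\Theta$. The converse was studied by Brendle \cite{Br} and by Walpuski \cite{Wa}. Walpuski's theorem produces instantons bubbling along a Cayley submanifold $Z$ from three hypotheses: that there is an unobstructed background instanton, that $Z$ is unobstructed, and that there is an unobstructed Fueter section over $Z$ in the sense of \cite{DS,Ha}. These are hard to check. Clarke and Oliveira \cite{CO} found an explicit family which bubbles along the zero section of the Bryant--Salamon manifold, and further examples with symmetry are given in \cite{CS}. At the end of \cite{CO} it is suggested to look for other cases in which the limiting bundle restricts to the positive spinor bundle of $Z$.

\subsection*{Summary of the main results}

We show that the obstructions in both problems disappear once we allow one explicit kind of point singularity. For $\omega\in\Lambda^2_7$ the $1$-form
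\[
\alpha_\omega=|x|^{-8}\,\iota_x\omega
\]
is an abelian instanton on $\R^8\setminus\{0\}$. A connection has a \emph{pole} at $p$ if, near $p$, it differs by a bounded term from the curved version of $\xi\otimes\alpha_\omega$, for some $\xi\in\fg$; see Definition \ref{def:pole}. A \emph{connection with poles} is smooth outside a closed discrete set of poles.

\begin{Mtheorem}\label{thm:A}
Let $A_0$ be a smooth connection on any $G$-bundle $P\to M$, and let $K\subsetneq M$ be a compact set, possibly empty, near which $A_0$ is an instanton. For all $k\in\mathbb{N}$ and $\theta>0$ there is an instanton with poles $A$ on $P$ which has holonomy $G$, has no pole on $K$, and satisfies
\[
\|A-A_0\|_{L^1(M)}+\|A-A_0\|_{C^k(K)}<\theta.
\]
\end{Mtheorem}

The manifold need not be compact or complete. If it is compact there are finitely many poles. The theorem is false without them: when $M$ is closed and $d\Theta=0$, the energy of a smooth instanton is a characteristic number of $P$, and this number can be negative, already on a flat torus.

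In the next statement we identify $\mathfrak{so}(3)$ with $\mathfrak{su}(2)$ and use the norm $|\xi|^2=-\operatorname{tr}\xi^2$.

\begin{Mtheorem}\label{thm:B}
Every closed embedded Cayley submanifold $Z\subset M$ is the bubbling locus, with multiplicity one, of a sequence of smooth $\SO(3)$-instantons on a fixed neighbourhood of $Z$.

More precisely, let $P\to M$ be an $\SO(3)$-bundle whose adjoint bundle restricts to $\Lambda^2_+Z$ on $Z$, and let $X\supset Z$ be compact; if $M$ is closed we may take $X=M$. Then there are an open set $\Omega\supset X$, a finite set $S\subset\Omega\setminus Z$, a bundle $P'$ equal to $P$ outside $Z$, and instantons $A_i$ on $P'|_\Omega$ with poles at $S$, such that:
\begin{enumerate}
\item[(a)] the $A_i$ converge in $C^\infty_{\rm loc}(\Omega\setminus(Z\cup S))$ to an instanton $A_{\lim}$ on $P|_\Omega$, which is smooth across $Z$;
\item[(b)] for some $\lambda_i\to0$ and every $z\in Z$, the pullbacks of the $A_i$ by $y\mapsto\exp_z(\lambda_iy)$ converge in $C^\infty_{\rm loc}$ to a charge-$1$ anti-self-dual connection on the normal space at $z$;
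\item[(c)] $|F_{A_i}|^2\rightharpoonup|F_{A_{\lim}}|^2+8\pi^2\delta_Z$ as measures on $\Omega\setminus S$.
\end{enumerate}
\end{Mtheorem}

The first assertion follows from the second by replacing $M$ with a tubular neighbourhood of each component of $Z$, where $P$ always exists, and then shrinking to avoid $S$. If $Z$ is spin, these local instantons lift to $\SU(2)$. So the behaviour found in \cite{CO} for one Cayley sphere occurs along every closed Cayley submanifold. For smooth closed loci, Tian's condition is the only local restriction on bubbling.

The results have two limitations. The poles have infinite energy, and we do not know whether on a noncompact manifold they can be pushed to infinity. We also do not treat singular Cayley cycles.

\subsection*{Outline of the proof}

The starting point is a magnetic Hardy inequality. Near a pole, the Weitzenb\"ock formula for the adjoint of the linearised equation contains a negative term of size $8r^{-8}$, while the magnetic Laplacian is bounded below by $10r^{-8}$. Hence a pole creates no obstruction, and the linearised equation has bounded solutions there. This is proved in Section \ref{sec:poles}.

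In Section \ref{sec:gas} we add to $A_0$ a fine gas of poles, arranged in clusters with total residue zero. Rotating the Lie algebra direction of a pole creates a point source in the equation. If the gas is strong enough, small rotations cancel the error of $A_0$ cell by cell. The use of many small sources follows Taubes and Donaldson, and the scaling is the one of the crushed ice problem \cite{RT}.

In Sections \ref{sec:fueter} and \ref{sec:bubble} we glue the basic instanton along $Z$. The linear analysis follows the scheme of \cite{Br,Wa}, and leaves two obstructions. One comes from the scale and framing of the bubbles, and the other from their position. The new point is that the restriction of the background connection to $Z$ controls the first, and its first normal derivative controls the second. Section \ref{sec:gas} provides backgrounds for which these data are nearly arbitrary, and a degree argument then cancels both obstructions.

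\section{Prerequisites from $\Spin(7)$ geometry}

\subsection{$\Spin(7)$-structures}

We refer to \cite{Jo,Wa} for the following facts. There is a splitting $\Lambda^2=\Lambda^2_7\oplus\Lambda^2_{21}$, and \eqref{eq:inst} says that $\pi_7F_A=0$. The spinor bundles are $\cS^-=\Lambda^1$ and $\cS^+=\Lambda^0\oplus\Lambda^2_7$. The operator
\[
D_Aa=(d_A^*a,\,2\pi_7d_Aa)
\]
is the twisted Dirac operator from $\cS^-$ to $\cS^+$, up to a zeroth order term independent of $A$. We write $c(\cdot)$ for its symbol. Every $\omega\in\Lambda^2_7$ with $|\omega|=2$ is the K\"ahler form of a complex structure for which the primitive $(1,1)$-forms lie in $\Lambda^2_{21}$ and $\cS^+\otimes\mathbb{C}=\Lambda^{0,\rm even}$.

Let $D$ denote the operator of a product connection. On a small ball it has a fundamental solution $\mathcal{G}$ with
\begin{equation}\label{eq:green}
|\mathcal{G}(x,y)|\le C|x-y|^{-7},\qquad|\nabla_y\mathcal{G}(x,y)|\le C|x-y|^{-8}.
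\end{equation}
Since $a-\mathcal{G}Da$ lies in the kernel of $D$, on the ball of half the radius we have
\begin{equation}\label{eq:potential}
|a(x)|\le C\int|Da(y)|\,|x-y|^{-7}dy+C\|a\|_{L^2}.
\end{equation}

\subsection{The linearised equation}

Put $e(A)=(0,2\pi_7F_A)$ and $Q(a)=(0,\pi_7[a\wedge a])$. Then $e(A+a)$ is the $\Lambda^2_7$-component of $e(A)+D_Aa+Q(a)$. The $\Lambda^0$-component is needed only for regularity, so we treat it loosely.

Let $A$ be smooth on $\Omega\setminus S$, with $\Omega$ open and $S$ finite. A \emph{gauge term} is a smooth bounded section of $\Lambda^0\otimes\fg_P$ over $\Omega\setminus S$. We write $\equiv$ for equality of distributions on $\Omega\setminus S$ modulo gauge terms. For operators, $\equiv$ means that the difference is bounded and takes values in a finite dimensional space of gauge terms. If $a$ is bounded and
\[
e(A)+D_Aa+Q(a)\equiv0,
\]
then $a$ is smooth on $\Omega\setminus S$ by elliptic regularity, and $A+a$ is an instanton.

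A \emph{right inverse} for $A$ over $\Omega$ is a bounded operator $R\colon L^\infty(\Omega)\to L^\infty(\Omega)$ with $D_AR\equiv1$. By the Neumann series, right inverses persist under changes of $A$ which are small in $L^\infty$. They also form a convex set. So in a compact family of connections, continuous in $L^\infty$, they can be chosen continuously if they exist for each member.

\begin{lemma}\label{lem:open}
If $A$ is smooth on $M$, and $\overline\Omega\ne M$ is compact, then $A$ has a right inverse over $\Omega$.
\end{lemma}

\begin{proof}
Choose a precompact open set $\Omega'\supset\overline\Omega$ whose closure is not $M$. If $\phi\in H^1_0(\Omega')$ and $D_A^*\phi=0$, then the extension of $\phi$ by zero vanishes, by unique continuation \cite{Ar}. G\aa rding's inequality and Rellich's theorem therefore give $\|\phi\|_{L^2}\le C\|D_A^*\phi\|_{L^2}$ on $H^1_0(\Omega')$. By duality $D_A$ has a bounded right inverse on $L^2(\Omega')$, and interior estimates give the $L^\infty$ bound on $\Omega$.
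\end{proof}

\section{Abelian poles}\label{sec:poles}

\subsection*{The model}

Let $\omega\in\Lambda^2_7(\R^8)$ have norm $2$. On $\R^8\setminus\{0\}$ use local orthonormal coframes with $e^0=dr$ and $\omega=e^{01}+e^{23}+e^{45}+e^{67}$. Then
\begin{equation}\label{eq:model}
d\alpha_\omega=r^{-8}(-6e^{01}+2e^{23}+2e^{45}+2e^{67}).
\end{equation}
This is a primitive $(1,1)$-form, so $\pi_7d\alpha_\omega=0$. The Clifford action of $i\,d\alpha_\omega$ on $\Lambda^{0,\rm even}$ has eigenvalues $0$ and $\pm8r^{-8}$.

We have $d^*(r^{-6}\omega)=6\alpha_\omega$, and on $M$ the operator $4\pi_7dd^*$ on $\Lambda^2_7$ is of Laplace type. Let $p\in M$ and let $\omega\in\Lambda^2_7|_p$ have norm $2$. Applying $d^*$ to a local fundamental solution, we obtain a smooth $1$-form $\alpha_{p,\omega}$ on a punctured ball $B(p,r_0)\setminus\{p\}$ such that, in normal coordinates,
\[
\pi_7d\alpha_{p,\omega}=0,\qquad|\nabla^j(\alpha_{p,\omega}-\alpha_\omega)|\le Cr^{-6-j}\quad(j=0,1).
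\]
All constants in this section are uniform for $p$ in a compact set.

\begin{definition}\label{def:pole}
A connection $A$ has a \emph{pole} at $p$ if, in some smooth trivialisation of $P$ near $p$, the form $A-\xi\otimes\alpha_{p,\omega}$ is bounded, for some $\omega$ and some nonzero $\xi\in\fg$.
\end{definition}

\subsection*{A Hardy inequality}

\begin{lemma}\label{lem:hardy}
Let $J=\frac23\omega-\frac53e^{01}$. For every real $1$-form $\alpha$ on $\R^8\setminus\{0\}$ and every complex function $u\in C_c^\infty(\R^8\setminus\{0\})$,
\[
\int|du-i\alpha u|^2\ge\int\big(5r^{-2}+\langle J,d\alpha\rangle\big)|u|^2.
\]
Moreover $\langle J,d\alpha_\omega\rangle=10r^{-8}$.
\end{lemma}

\begin{proof}
The last claim follows from \eqref{eq:model}. Put $\nabla=d-i\alpha$ and $j=\operatorname{Im}(\bar u\nabla u)$, so that
\[
dj(e_a,e_b)=2\operatorname{Im}(\overline{\nabla_au}\,\nabla_bu)-d\alpha(e_a,e_b)|u|^2.
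\]
Since $d^*\omega=0$ and $d^*e^{01}=-6r^{-1}e^1$, we have $\int\langle J,dj\rangle=\int10r^{-1}j(e_1)$. Hence
\[
\int\langle J,d\alpha\rangle|u|^2\le\int\Big(-2\operatorname{Im}(\overline{\nabla_0u}\,\nabla_1u)-\frac{10}rj(e_1)+\frac23\sum_{a\ge2}|\nabla_au|^2\Big).
\]
Expanding $|\nabla_0u-i\nabla_1u+5u/r|^2\ge0$ bounds the first two terms by
\[
|\nabla_0u|^2+|\nabla_1u|^2+25r^{-2}|u|^2+5r^{-1}\partial_r|u|^2.
\]
Finally, $\int5r^{-1}\partial_r|u|^2=-30\int r^{-2}|u|^2$.
\end{proof}

\begin{corollary}\label{cor:coercive}
Let $D_q$ be the operator $D$ twisted by $d-iq\alpha_{p,\omega}$. If $r_0$ is small, then for all $q\in\R$ and all $\phi$ compactly supported in $B(p,r_0)\setminus\{p\}$,
\[
\int|D_q^*\phi|^2\ge\frac12\int\big(r^{-2}+|q|r^{-8}\big)|\phi|^2.
\]
\end{corollary}

\begin{proof}
Norms are in $L^2$. The Weitzenb\"ock formula gives
\[
\|D_q^*\phi\|^2\ge\|\nabla\phi\|^2-(8+Cr_0)|q|\int r^{-8}|\phi|^2-C\|\phi\|\big(\|\phi\|+\|\nabla\phi\|\big).
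\]
Apply Lemma \ref{lem:hardy} to the components of $\phi$ in an orthonormal frame, or to their conjugates if $q<0$. This gives $(1+Cr_0)\|\nabla\phi\|^2\ge\int(5r^{-2}+10|q|r^{-8})|\phi|^2$, and in particular $\|\phi\|\le r_0\|\nabla\phi\|$. The claim follows.
\end{proof}

\subsection*{The linear equation near a pole}

\begin{proposition}\label{prop:pole}
Fix $\xi\in\fg$ and put $B=\rho^6\xi\otimes\alpha_{p,\omega}$, with $\rho>0$ small. There is a linear operator $R_p$ with $D_BR_pf=f$ on $B(p,r_0)\setminus\{p\}$ such that
\[
|f|\le(1+r/\rho)^{-10}\quad\Longrightarrow\quad|R_pf|\le C\rho\,(1+r/\rho)^{-7}\ \text{ for } r\le\rho^{1/2},
\]
where $C$ is independent of $\rho$.
\end{proposition}

\begin{proof}
Decompose $\fg\otimes\mathbb{C}$ under $\operatorname{ad}\xi$. It is enough to treat $D_q$ when $q=0$ and when $q$ is a fixed nonzero multiple of $\rho^6$, and then to take real parts.

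Let $q\ne0$ and put $\ell=\min(r,r^4/\rho^3)$. Corollary \ref{cor:coercive} says that $\|\phi/\ell\|_{L^2}\le C\|D_q^*\phi\|_{L^2}$. The Riesz representation theorem gives $\phi$, in the completion of the test sections, with $D_qD_q^*\phi=f$. We take $R_pf=a=D_q^*\phi$. Then
\[
\|a\|_{L^2}\le C\|\ell f\|_{L^2}\le C\rho^5.
\]
The curvature is $O(\ell^{-2})$, so on $B_x=B(x,\ell(x)/2)$ the connection form is $O(\ell^{-1})$ in a radial gauge. For $r(x)\le r_0/2$, elliptic estimates give
\begin{equation}\label{eq:local}
|a(x)|\le C\ell(x)^{-4}\|a\|_{L^2(B_x)}+C\ell(x)\sup_{B_x}|f|.
\end{equation}
In particular $|a|\le C\rho^5r^{-4}$ for $\rho\le r\le r_0/2$.

For $r(x)\le\rho$ we use Agmon's method \cite{Ag}. Let $\psi=-\kappa\min(\operatorname{dist}(x,\cdot),r(x)/2)/\ell(x)$, so that $|d\psi|\le C\kappa/\ell$. For $\kappa$ small, coercivity applied to $e^\psi\phi$ gives $\|e^\psi\phi/\ell\|_{L^2}\le C\|e^\psi a\|_{L^2}$. Testing the equation against $e^{2\psi}\phi$ then gives
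\[
\|e^\psi a\|_{L^2}\le C\|\ell e^\psi f\|_{L^2}\le C\ell(x)^5+C\rho^5e^{-\kappa r(x)/2\ell(x)}\le C\ell(x)^5.
\]
The last step uses $r/\ell=(\rho/r)^3$ and $\rho/\ell=(\rho/r)^4$. By \eqref{eq:local}, $|a|\le C\rho$ for $r\le2\rho$.

Let $\beta$ be a cutoff equal to $0$ for $r\le\rho$ and to $1$ for $r\ge2\rho$. The bounds just proved show that $|D(\beta a)|\le C(1+r/\rho)^{-10}$. So \eqref{eq:potential} gives
\[
|\beta a|\le C\rho(1+r/\rho)^{-7}+C\rho^5,
\]
and the first term dominates when $r\le\rho^{1/2}$. If $q=0$, Corollary \ref{cor:coercive} holds on the unpunctured ball. It gives a solution with $\|a\|_{L^2}\le C\|rf\|_{L^2}\le C\rho^5$, to which \eqref{eq:potential} applies directly.
\end{proof}

\section{Solutions from a gas of poles}\label{sec:gas}

Both main theorems rest on the following result.

\begin{proposition}\label{prop:gas}
Let $\Omega_1\Subset\Omega$ be open sets, possibly empty, where $\Omega_1$ has smooth boundary. Let $A_0$ be a connection on $P$ with finitely many poles, all in $\Omega_1$, which over $\Omega$ is an instanton with a right inverse. Let $X$ be compact and let $\gamma$ be a finite union of smooth embedded arcs.

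For every $\theta>0$ there are a connection $A$ with finitely many poles, and an open set $\Omega'$ containing $X$ and these poles, such that:
\begin{enumerate}
\item[(i)] over $\Omega'$, the connection $A$ is an instanton with a right inverse;
\item[(ii)] $\|A-A_0\|_{L^1(M)}\le\theta$, and $|A-A_0|\le\theta$ on $\Omega_1\cup\gamma$;
\item[(iii)] as $\theta\to0$, $A\to A_0$ in $C^\infty_{\rm loc}$ on the complement of the poles in $\Omega_1$.
\end{enumerate}
For a compact family of smooth connections $A_0$, continuous in $C^\infty$, the resulting connections have the same poles and the same $\Omega'$, and vary continuously in $L^\infty(\Omega')$ and in $C^\infty_{\rm loc}$ away from the poles.
\end{proposition}

\begin{proof}
Choose a precompact open set $\Omega'\supset X\cup\overline\Omega_1\cup\gamma$ with smooth, possibly empty, boundary, and put $Y=\Omega'\setminus\overline\Omega_1$. Cover $\overline Y$ by finitely many small balls. On each, fix a trivialisation of $P$ and an orthogonal frame $\omega_1,\dots,\omega_7$ of $\Lambda^2_7$ with $|\omega_b|=2$. Fix a basis $\xi_1,\dots,\xi_n$ of $\fg$.

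We shall choose $\theta$ small, then $L$ large, then $m$ large, and finally $\epsilon$ small. Constants $C$ depend on none of these, and $o(1)$ refers to $\epsilon\to0$. It is enough to prove (ii) with $C\theta$ in place of $\theta$. Put
\[
\rho=(m\epsilon^8)^{1/6},\qquad d=\epsilon^{8/7},\qquad\text{so that}\quad\rho\ll d\ll\epsilon\ll\rho^{1/2}.
\]

\smallskip\noindent\emph{Step 1: the gas.}
Take a maximal family of disjoint balls $B(x_i,\epsilon)\subset Y\setminus\gamma$. Every point of $Y$ is within $C\epsilon$ of some $x_i$. For each $i$, work in one of the fixed charts which contains a ball of definite size about $x_i$. In $B(x_i,d)$ choose a cluster of $14n$ points $p$, at mutual distances at least $d/C$, labelled by the pairs $(\xi_p,\omega_p)=(\pm\xi_a,\omega_b)$. Write
\[
r_p=\operatorname{dist}(p,\cdot),\qquad\alpha_p=\alpha_{p,\omega_p},\qquad B_p=\rho^6\xi_p\otimes\alpha_p.
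\]
We use rescalings of fixed cutoff functions. Let $\chi_p$ equal $1$ for $r_p\le\epsilon/4$ and $0$ for $r_p\ge\epsilon/2$. Let $\kappa_p$ equal $0$ for $r_p\le\rho$ and $1$ for $r_p\ge2\rho$. Put $\beta=\prod_p\kappa_p$ and $\beta_p=\prod_{p'\ne p}\kappa_{p'}$. Define
\[
A_1=\beta A_0+\sum_p\beta_p\chi_pB_p\quad\text{on }B(x_i,\epsilon),
\]
and $A_1=A_0$ elsewhere. Thus $A_1=B_p$ for $r_p\le\rho$.

Introduce the weights
\[
U_p=\frac{\epsilon^8\,\mathbf{1}_{r_p\le\epsilon/2}}{(\rho+r_p)^7},\qquad V_p=\frac{\epsilon^8\rho^2\,\mathbf{1}_{r_p\le\epsilon/4}}{(\rho+r_p)^{10}},\qquad U=\epsilon+\sum_pU_p,\qquad V=1+\sum_pV_p,
\]
and the norm $\|f\|=\sup_{\Omega'}|f|/V$. For $r_p\le\epsilon/4$ we have $U_p=\epsilon^{12/5}\rho^{-7/5}V_p^{7/10}$ and $U_p^2\le V_p/m$. Elsewhere $U_p\le C\epsilon$. Hence
\begin{equation}\label{eq:weights}
U\le C\epsilon^{1/2}V,\qquad U^2\le C(m^{-1}+\epsilon^2)V.
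\end{equation}
Call a term \emph{negligible} if it is bounded by $C_{L,m}U$. Its norm is then $o(1)$.

The following bounds are immediate. Where $r_p\ge d/C$ we have $U_p\le C$ and $V_p\le C/\rho$, so $U_pU_{p'}\le CU$ for $p\ne p'$. Where $r_p\le2\rho$ we have $\rho^{-1}\le CmU$. Where $\rho\le r_p\le\epsilon/2$ we have $|B_p|\le CmU_p$. They imply that, up to negligible terms,
\begin{equation}\label{eq:cut}
\begin{aligned}
D_{A_1}(\beta b)&=\beta D_{A_0}b&&\text{if }|b|\le C,\\
D_{A_1}(\beta_pb)&=\beta_pD_{B_p}b&&\text{if }|b|\le CU_p,
\end{aligned}
\end{equation}
and that $1-\beta$ and $(1-\beta_p)V_p$ are negligible. They also give
\[
e(A_1)=e(A_0)+\sum_p\big(0,2\pi_7(d\chi_p\wedge B_p)\big)+\text{negligible}.
\]
In a cluster, the terms with labels $(\xi_a,\omega_b)$ and $(-\xi_a,\omega_b)$ cancel up to $C\rho^6(d\epsilon^{-9}+\epsilon^{-7})=o(1)$. Therefore
\begin{equation}\label{eq:error}
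\|e(A_1)-e(A_0)\|=o(1).
\end{equation}

\smallskip\noindent\emph{Step 2: rotating a pole.}
For $\zeta\in\fg$ put
\[
b_{p,\zeta}=m^{-1}\beta_p\chi_p\,d_{B_p}(\kappa_p\zeta),\qquad\text{so that}\quad|b_{p,\zeta}|\le C|\zeta|U_p.
\]
As $B_p$ is an instanton, $\pi_7d_{B_p}d_{B_p}(\kappa_p\zeta)=0$. So by \eqref{eq:cut},
\[
D_{A_1}b_{p,\zeta}\equiv g_{p,\zeta}+\text{negligible},\qquad g_{p,\zeta}=\big(0,\,2\epsilon^8\pi_7(d\chi_p\wedge\alpha_p)\otimes[\xi_p,\zeta]\big).
\]
We have $|g_{p,\zeta}|\le C|\zeta|$. In the notation of \eqref{eq:model}, $\pi_7e^{01}=\omega/4$. Hence, in the fixed frames,
\[
\int g_{p,\zeta}=-\tfrac12\operatorname{Vol}(S^7)\,\epsilon^8\big(\omega_p\otimes[\xi_p,\zeta]+O(\epsilon|\zeta|)\big).
\]
Since $\fg=[\fg,\fg]$, the elements $\omega_p\otimes[\xi_p,\zeta]$ of a single cluster span $\Lambda^2_7\otimes\fg$.

\smallskip\noindent\emph{Step 3: a parametrix.}
We construct a linear operator $R$ with
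\begin{equation}\label{eq:param}
|Rf|\le C\sup_{\Omega_1}|f|+C_L\|f\|U,\qquad D_{A_1}R\equiv1+\cE,\qquad\|\cE\|\le C/L+o(1).
\end{equation}
Let $\|f\|\le1$. Let $R_0$ be the given right inverse, and let $\chi\in C_c^\infty(\Omega\cap\Omega')$ equal $1$ near $\overline\Omega_1$. With $R_p$ from Proposition \ref{prop:pole}, put
\[
a'=\beta\chi R_0(\mathbf{1}_{\Omega_1}f)+\sum_p\beta_p\chi_pR_p(V_pf/V).
\]
The $p$-th summand is bounded by $CU_p$. We have $f=\mathbf{1}_{\Omega_1}f+\mathbf{1}_Yf/V+\sum V_pf/V$, so \eqref{eq:cut} gives
\[
D_{A_1}a'\equiv f-g+\text{negligible}.
\]
Here $g$ consists of $\mathbf{1}_Yf/V$ and the terms containing $d\chi$ or $d\chi_p$. It vanishes outside $Y$, and $|g|\le C$.

Partition $Y$ into measurable cells $Y_i\subset B(x_i,C\epsilon)$. By Step 2 there are $\zeta_p\in\fg$, and gauge terms $s_i$ which are $\fg$-multiples of a fixed bump function in $B(x_i,\epsilon)$, all bounded by $C$ and linear in $g$, such that
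\[
g_i=\mathbf{1}_{Y_i}g-\sum_{p\in B(x_i,d)}g_{p,\zeta_p}-s_i
\]
has integral zero. By \eqref{eq:green}, $|\mathcal{G}g_i|\le C\epsilon(1+\operatorname{dist}(x_i,\cdot)/\epsilon)^{-8}$. Let $h_i$ be $\mathcal{G}g_i$, cut off between the radii $L\epsilon$ and $2L\epsilon$. Then $Dh_i-g_i$ is $O(L^{-9})$ and is supported in $B(x_i,2L\epsilon)$. A point lies in at most $CL^8$ of these balls. So the sum of these errors is $O(1/L)$, and $\sum|h_i|\le C_L\epsilon$. In particular, replacing $Dh_i$ by $D_{A_0}h_i$ makes a negligible change. It follows that
\[
Rf=a'+\sum_pb_{p,\zeta_p}+\beta\sum_ih_i
\]
satisfies \eqref{eq:param}.

\smallskip\noindent\emph{Step 4: the nonlinear equation.}
On the ball $\|f+e(A_0)\|\le\theta$ consider the map
\[
f\longmapsto-e(A_1)-\cE f-Q(Rf).
\]
On this ball $\|f\|\le C$, and $\sup_{\Omega_1}|f|\le\theta$ because $e(A_0)$ vanishes on $\Omega_1$. Hence
\begin{equation}\label{eq:size}
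|Rf|\le C\theta+C_LU.
\end{equation}
By \eqref{eq:weights}, \eqref{eq:error} and \eqref{eq:param}, the image lies within $C\theta^2+C/L+C_L/m+o(1)$ of $-e(A_0)$. The Lipschitz constant is at most $C\theta+C/L+C_L/m+o(1)$. With the parameters chosen in the stated order, the map is a contraction of the ball.

For the fixed point $f$, the connection $A=A_1+Rf$ is an instanton over $\Omega'$. It has poles in the sense of Definition \ref{def:pole}, because $U$ is bounded for fixed $\epsilon$. The estimate for the Lipschitz constant also shows that $D_AR\equiv1+\cE'$ with $\|\cE'\|<1$. So $A$ has the right inverse $R(1+\cE')^{-1}$. To obtain a connection on $M$, cut off $Rf$ very near $\partial\Omega'$ and shrink $\Omega'$ slightly. This proves (i).

On $\Omega_1\cup\gamma$ we have $A_1=A_0$ and $U=\epsilon$. Also $\int_{\Omega'}U\le C\epsilon$ and $\int|A_1-A_0|\le Cm\epsilon$. So (ii) follows from \eqref{eq:size}. On $\Omega_1$, the section $D_{A_0}Rf+Q(Rf)$ is the gauge term produced by $R_0$. It has size $O(\theta)$ and lies in a fixed finite dimensional space, so (iii) follows from elliptic estimates.

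For a family, choose $R_0$ continuously. The points $p$, the forms $B_p$ and the operators $R_p$ do not depend on the parameter, and the fixed point of a contraction depends continuously on it.
\end{proof}

\begin{proof}[Proof of Main Theorem \ref{thm:A}]
Choose a precompact neighbourhood $\Omega$ of $K$, with $\overline\Omega\ne M$, on which $A_0$ is an instanton. The pairs generating a dense subgroup of $G$ form a nonempty open subset of $G\times G$; see \cite{Fi}. In a small ball outside $\overline\Omega$, choose two embedded loops which meet only at their base point, and let $\gamma$ be their union. A change of $A_0$ in a thin neighbourhood of $\gamma$, small in $L^1$, makes their holonomies such a pair.

By Lemma \ref{lem:open} we can apply Proposition \ref{prop:gas}, with $\Omega_1\supset K$. If $M$ is closed, take $X=M$. Otherwise apply it repeatedly along a compact exhaustion $X_1\subset X_2\subset\cdots$ with $K\cup\gamma\subset X_1$. At step $j+1$, take for $\Omega_1$ a neighbourhood of $X_j$ and of all the poles already present. By (ii) and (iii), we can make the successive changes summable in $L^1(M)$, in $L^\infty$ on each $X_j$ from step $j+1$ on, and in $C^\infty_{\rm loc}$ away from the poles. No pole is added in $X_j$ after step $j$. The limit $A$ is an instanton with poles, and it satisfies the required estimate.

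As $A$ is uniformly close to the modified $A_0$ along $\gamma$, its restricted holonomy group is dense in $G$. The Lie algebra of this group is therefore an ideal of $\fg$. The connected subgroup of $G$ defined by an ideal is closed, so the holonomy is $G$.
\end{proof}

\section{Fueter sections and backgrounds}\label{sec:fueter}

From now on $G=\SO(3)$, and $Z$, $P$, $X$ are as in Main Theorem \ref{thm:B}.

\subsection{The basic instanton along $Z$}

Let $N$ be the normal bundle of $Z$, with points $(z,y)$, and put $r=|y|$. Write $\Lambda^\pm=\Lambda^2_\pm N$. Then $\Lambda^-\subset\Lambda^2_{21}$ and $\Lambda^+\cong\Lambda^2_+Z$; see \cite{Wa}. Choose a connection on $TM|_Z$ which preserves $\Theta$ and the splitting $TZ\oplus N$. It splits $TN$ into horizontal and vertical parts, and so defines a $\Spin(7)$-structure $\Theta_0$ on $N$.

Identify a tube about $Z$ in $N$ with one in $M$ by the exponential map. Then $\Theta=\Theta_0+O(r)$. Identify the two bundles $\Lambda^2_7$ by an isomorphism which is the identity along $Z$, and write
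\[
\pi_7=\pi_7^0+\pi_7^1+O(r^2),
\]
with $\pi^1_7$ linear in $y$. On the tube we identify $\fg_P$ with the pullback of $\Lambda^+$.

Over $N\setminus Z$, reflection in $y^\perp$ identifies the pullbacks of $\Lambda^+$ and $\Lambda^-$. We use it to replace $\Lambda^+$ by $\Lambda^-$ along $Z$, and this defines $P'$. If $\zeta$ is a smooth section of $\fg_P$, then $r^2\zeta$ is a smooth section of $\fg_{P'}$. Let $\nabla^\pm$ be the pulled back connections and put $\eta=\nabla^--\nabla^+$. This is a vertical $1$-form of size $O(1/r)$.

Given $\lambda>0$ and $h\in C^\infty(Z)$, put
\[
\lambda_z=\lambda e^{h(z)},\qquad u=\frac{\lambda_z^2}{\lambda_z^2+r^2},\qquad w=(\lambda^2+r^2)^{1/2},\qquad I=\nabla^++u\eta.
\]
The connection $I$ is smooth on the pullback of $\Lambda^-$. On the fibre $N_z$ it is the charge-$1$ anti-self-dual connection of scale $\lambda_z$. Let $F^v$ be its fibrewise curvature, $d^v$ and $d^v_I$ the fibrewise derivatives, and $D^v$ the vertical part of the Dirac operator of $\Theta_0$ and $I$.

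Consider one fibre at scale $1$. The $L^2$ kernel $\cK$ of $D^v$ is the $8$-dimensional tangent space of the framed moduli space \cite{DS,Wa}. It consists of vertical $1$-forms, and splits as $\cK_\ev\oplus\cK_\od$, where
\[
\cK_\ev=\{\iota_vF^v:v\in N_z\},\qquad\cK_\od=\{k(s,\zeta):s\in\R,\ \zeta\in\Lambda^+_z\},
\]
\[
k(s,\zeta)=2s\,u(1-u)\eta-d^v_I\big((1-u)\zeta\big).
\]
Here parity refers to the components, in constant frames of $\Lambda^+$ and $TN$, as functions of $y$. Even elements decay like $r^{-4}$ and odd ones like $r^{-3}$. Horizontal Clifford multiplication anticommutes with the vertical Dirac operator. So for each unit horizontal covector $e$, the map $c(e)$ is an isometry from $\cK$ onto the $L^2$ kernel $\cC=\cC_\ev\oplus\cC_\od$ of $(D^v)^*$, and it preserves parity. Elements of $\cC$ have no $\Lambda^0$-component.

These spaces form vector bundles over $Z$. For a section $s$ of one of them, put $\widehat s(z,y)=s(z)(y/\lambda_z)$. For a section $f=O(w^{-3/2})$ of $\cS^+\otimes\fg_{P'}$ over $N$, define $\Pi f\in\Gamma(\cC)$ by requiring $f-\widehat{\Pi f}$ to be orthogonal on each fibre to the rescaled space $\cC$.

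We write $|f|_*=|f|+w^{1/2}[f]_{1/2}$. The H\"older seminorm is taken with respect to $I$, over the ball about the given point whose radius is a small fixed multiple of $w$. The following result is a variant of the model estimates in \cite{Br,Wa}. We prove it in the Appendix.

\begin{lemma}\label{lem:model}
Consider the flat model $Z=\R^4\subset\R^8$, with $\lambda=1$ and $h=0$, and let $\frac12\le\mu\le\frac52$. If $|f|_*\le w^{-1-\mu}$ and $\Pi f=0$, then $D_Ia=f$ has a unique solution $a=O(w^{-1/2})$ orthogonal to $\cK$ on every fibre. It satisfies $|a|_*+w|\nabla a|_*\le Cw^{-\mu}$.
\end{lemma}

If $f$ is independent of $z$, then so is $a$, by uniqueness. So the lemma also inverts $D^v$ on one fibre, equivariantly.

\subsection{The two obstructions}

Let $A$ be an instanton on $P$ which is smooth near $Z$. Suppose that
\[
A=\nabla^++b,\qquad b=\sigma+b_1+O(r^2),
\]
where $\sigma=\sum e^a\otimes\sigma_a$ is pulled back from $Z$ and $b_1$ is linear in $y$. Let $\chi$ be a cutoff function of $r$ equal to $1$ near $Z$, and put
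\begin{equation}\label{eq:ansatz}
A'=A+\chi u(\eta-b).
\end{equation}
Near $Z$ this is $I+(1-u)b=(1-u)A+u\nabla^-$, a smooth connection on $P'$. The formula for the curvature of a convex combination gives, near $Z$,
\begin{equation}\label{eq:curv}
\begin{split}
F_{A'}={}&(1-u)F_A+F^v+2u(1-u)\,dh\wedge\eta+\big(u(1-u)[\eta\wedge b]-d^vu\wedge b\big)\\
&+uF_{\nabla^-}-u(1-u)\big(2\,dh\wedge b+\tfrac12[b\wedge b]\big).
\end{split}
\end{equation}
If $b=e\otimes\zeta$ for a covector $e$, the bracket on the first line is $d_I^v((1-u)\zeta)\wedge e$.

We have $\pi_7F_A=0$ and $\pi_7^0F^v=0$. So the leading part of $e(A')$ is
\[
e_{-1}=\lambda_z^{-1}\sum_ac(e^a)\,\widehat{k(\partial_ah,\sigma_a)}+2\pi^1_7F^v.
\]
It is odd, and of size $\lambda^2w^{-3}$. Its projection is $\Pi e_{-1}=\lambda_z^{-1}\fF(h,\sigma)$, where
\[
\fF(h,\sigma)=\sum_ac(e^a)\,k(\partial_ah,\sigma_a)+\fF_0\ \in\ \Gamma(\cC_\od)
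\]
and $\fF_0$ is independent of $\lambda$, $h$ and $\sigma$. The condition $\fF=0$ is the Fueter equation for the scale and framing of the bubbles; compare \cite[Theorem 1.1]{Br}. The bundle map $\sigma\mapsto\fF(0,\sigma)-\fF_0$ is onto $\cC_\od$. Indeed, for fixed $\zeta\ne0$ the map $e\mapsto c(e)k(0,\zeta)$ is already an injection between spaces of dimension $4$.

The obstruction in $\cC_\ev$ appears at the next order. Let $\mathcal{T}_z$ be the space of horizontal $\Lambda^+$-valued $1$-forms $\tau$ along $N_z$ which are linear in $y$ and satisfy $\pi^0_7d^v\tau=0$. By \eqref{eq:curv}, a summand $\tau$ of $b_1$ contributes to $e(A')$ the leading term
\[
e_\tau=D^v\big((1-u)\tau\big).
\]
It is even, and of size $\lambda^2w^{-2}$. Its projection is independent of the scale.

\begin{lemma}\label{lem:force}
The bundle map $\mathcal{T}\to\cC_\ev$ given by $\tau\mapsto\Pi e_\tau$ is onto.
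\end{lemma}

\begin{proof}
Work on one fibre at scale $1$, and let $\phi=c(e)\iota_vF^v$ be a nonzero element of $\cC_\ev$. Then $\phi=\phi_0+O(r^{-6})$, where $\phi_0\ne0$ is homogeneous of degree $-4$ and solves the untwisted Dirac equation on $\R^4\setminus\{0\}$. Its Kelvin transform $\tau=r^5c(dr)^*\phi_0$ is a horizontal $1$-form. It is homogeneous of degree $1$ and solves the untwisted Dirac equation, so it is linear and lies in $\mathcal{T}_z$. Integrating by parts,
\[
\int\langle e_\tau,\phi\rangle=\lim_{R\to\infty}\int_{r=R}\langle c(dr)\tau,\phi\rangle=\int_{r=1}|\phi_0|^2>0.
\]
So no nonzero element of $\cC_\ev$ is orthogonal to the image.
\end{proof}

\subsection{A family of backgrounds}

Fix $\sigma_0$ with $\fF(0,\sigma_0)=0$. For $\zeta\in\Gamma(\Lambda^+)$, write $\nabla^++\sigma^\zeta$ for the transform of the connection $\nabla^++\sigma$ over $Z$ by $\exp\zeta$. The linearisation of $(h,\zeta)\mapsto e^{-h}\fF(h,\sigma_0^\zeta)$ at $(0,0)$ is an operator of Dirac type. Fix a finite dimensional space $W_0$ of smooth sections complementary to its image.

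\begin{proposition}\label{prop:back}
There is a constant $C_0$ with the following property. Let $W_\od\supset W_0$ and $W_\ev$ be finite dimensional spaces of smooth sections of $\cC_\od$ and $\cC_\ev$, with their $L^2$ norms. Then there is $\delta_1>0$ such that, for every $T>0$, there are continuous families $A_t$ and $h_t\in C^\infty(Z)$, parametrised by
\[
t=(t_1,t_2)\in W_\od\times W_\ev,\qquad|t_1|\le\delta_1,\quad|t_2|\le T,
\]
for which the following hold.
\begin{enumerate}
\item[(i)] The $A_t$ are instantons on $P$, with right inverses, over one open set $\Omega\supset X$. They have the same finite set $S$ of poles, and $S\cap Z=\emptyset$.
\item[(ii)] Near $Z$ we have $A_t=\nabla^++\sigma_t+\tau_t+b'_t+O(r^2)$, where $\sigma_t$ is pulled back from $Z$, $\tau_t\in\Gamma(\mathcal{T})$, and $b_t'$ is linear in $y$. The $C^3(Z)$ norms of $h_t$, $\sigma_t$ and $b_t'$ are at most $C_0$.
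\item[(iii)] $\Pi e_{\tau_t}=t_2$. The section $c_t=e^{-h_t}\fF(h_t,\sigma_t)$ lies in $W_\od$, and $|c_t-t_1|\le\delta_1/2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Using right inverses of the two surjective bundle maps above, choose $\sigma(t_1)$ affine in $t_1$ and $\tau_t$ linear in $t_2$, with
\[
\sigma(0)=\sigma_0,\qquad\fF(0,\sigma(t_1))=t_1,\qquad\Pi e_{\tau_t}=t_2.
\]
For $\sigma=\sigma(t_1)$, the equation
\begin{equation}\label{eq:fueter}
e^{-h}\fF(h,\sigma^\zeta)=c,\qquad c\in W_\od,
\end{equation}
has the solution $(h,\zeta,c)=(0,0,t_1)$. At $t_1=0$ its linearisation is onto in H\"older spaces, and so is invertible on a closed complement of its kernel. Choose $\delta_1$ so that for $|t_1|\le\delta_1$ it remains invertible on that complement, and $\|\sigma(t_1)-\sigma_0\|_{C^5}\le1$. By the implicit function theorem, if $\sigma$ is close to $\sigma(t_1)$ in $C^8$, then \eqref{eq:fueter} has a solution close to $(0,0,t_1)$ in $C^8$. It depends continuously on $(\sigma,t_1)$, and it is smooth by elliptic regularity.

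We next construct instantons near $Z$. The untwisted Dirac operator on $\R^4$ maps the homogeneous polynomials of degree $j+1$ onto those of degree $j$. So we can add terms homogeneous in $y$ to $\nabla^++\sigma(t_1)+\tau_t$, one degree at a time, to obtain connections $A^0_t$ with $e(A^0_t)=O(r^{20})$. Since $\pi_7^0d^v\tau_t=0$, the added linear term depends only on $\sigma(t_1)$. It is therefore bounded in $C^4$ independently of $W_\od$, $W_\ev$ and $T$.

Let $\chi_\delta$ be a cutoff equal to $1$ for $r\le\delta$ and to $0$ for $r\ge2\delta$. As $\delta\to0$, $\chi_\delta e(A^0_t)\to0$ in $C^{15}$. By Lemma \ref{lem:open} and the contraction mapping theorem, on a fixed tube we can solve
\[
D_{A_t^0}a+Q(a)\equiv-\chi_\delta e(A^0_t),
\]
continuously in $t$, with $a$ as small as we like in $C^{10}$ near $Z$. Then $A^0_t+a$ is an instanton for $r<\delta$. Extend these connections to $M$ by a cutoff. Lemma \ref{lem:open} and Proposition \ref{prop:gas}, with $\Omega_1$ a smaller tube, now give a family which satisfies (i) and is as close as we like to $A_t^0$ in $C^{10}$ near $Z$.

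Finally, solve \eqref{eq:fueter} with $\sigma$ the restriction of this family to $Z$. This defines $h_t$, $\zeta_t$ and $c_t$. Apply a gauge transformation supported in $\Omega_1$ which equals $\exp\zeta_t$ on $Z$, and whose normal derivative removes the vertical component of the connection along $Z$. Its $2$-jet along $Z$ can be taken as close to that of the identity as we like. This gives (ii) and (iii).
\end{proof}

\section{Bubbling}\label{sec:bubble}

Take a family as in Proposition \ref{prop:back}. In this section constants $C$ may depend on $C_0$, but not on $W=W_\od\oplus W_\ev$ or on $T$. Constants $C_T$ may depend on everything except $\lambda$ and $t$, and $o(1)$ refers to $\lambda\to0$.

Let the cutoff $\chi$ of \eqref{eq:ansatz} be supported in a tube whose closure lies in $\Omega\setminus S$. Outside this tube put $w=1$ and $|f|_*=|f|$. Define
\[
\|f\|=\sup_\Omega\,(w/\lambda)^{3/2}|f|_*.
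\]

\subsection{Approximate solutions}

Form $A'$ from $A_t$ and $h_t$. On each fibre, use Lemma \ref{lem:model}, with $\mu=2$ and $\mu=1$ respectively, to solve
\[
D^va_0=\lambda^{-1}\widehat{c_t}-e_{-1},\qquad D^va_1=\widehat{t_2}-e_{\tau_t}.
\]
Then $|a_0|_*\le C\lambda^2w^{-2}$ and $|a_1|_*\le C_T\lambda^2w^{-1}$. The same bounds hold for their horizontal derivatives, and for $w$ times their vertical derivatives. Put $\tilde A=A'+\chi(a_0+a_1)$. We claim that
\begin{equation}\label{eq:approx}
e(\tilde A)=\chi\big(\lambda^{-1}\widehat{c_t}+\widehat{t_2}\big)+e',\qquad|e'|_*\le C\lambda^2w^{-2}+C_T\lambda^2w^{-1}.
\end{equation}
Indeed, consider the terms of $e(A')-e_{-1}-e_{\tau_t}$ given by \eqref{eq:curv}. Those which involve only $h_t$, $\sigma_t$, $b'_t$ and the geometry are at most $C\lambda^2w^{-2}$. All others contain a further factor $r$, and so are at most $C_T\lambda^2w^{-1}$. The terms coming from the cutoff are at most $C_T\lambda^2$. Finally, adding $a=a_0+a_1$ changes $e$ by $D^va$, together with terms of the form $\nabla_{\rm hor}a$, $O(r)\nabla a$, $O(1+|b|)a$ and $Q(a)$. These obey the same bounds.

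In particular $\|e'\|\le C_1$ for small $\lambda$, where $C_1$ is independent of $W$ and $T$.

\subsection{The linear problem}

\begin{lemma}\label{lem:lin}
For every $\theta>0$ there are a choice of $W$ and a constant $C_\theta$ with the following property. For every $T$ and all small $\lambda$ there are linear operators $R$ and $\Xi$, continuous in $t$, where $\Xi$ takes values in $W$, such that
\[
D_{\tilde A}Rf\equiv f-\chi\,\widehat{\Xi f}+\cE f,\qquad\|\cE\|\le C\theta,\qquad|\Xi f|\le C_\theta\|f\|,
\]
and
\begin{equation}\label{eq:Rbound}
|Rf|_*\le\big(C\theta(\lambda/w)^3+C_T\lambda(\lambda/w)^{1/2}\big)\|f\|.
\end{equation}
\end{lemma}

\begin{proof}
The operator $\mathfrak{D}=\sum c(e^a)\nabla_a\colon\Gamma(\cK)\to\Gamma(\cC)$ is elliptic on $Z$. Cutting off the kernel of a parametrix close to the diagonal, we obtain a pseudodifferential operator $\mathfrak{Q}$ of order $-1$ with $\|\mathfrak{Q}\|_{C^0\to C^{1/2}}\le\theta$, such that $1-\mathfrak{D}\mathfrak{Q}$ is smoothing. Approximate the latter to within $\theta$, in the same norm, by a finite rank operator $\Xi_0$ with smooth image. Choose $W$ to contain this image and $W_0$.

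Now fix $T$, and let $\|f\|\le1$. Let $\delta$ be small, depending on $T$ and $\theta$. Let $\chi_\delta$ be as before, and put $\chi'=\chi_{2\delta}$. Put
\[
g=\Pi(\chi_\delta f),\qquad f^\perp=\chi_\delta f-\widehat g,\qquad\Xi f=\Xi_0g.
\]
Then $|g|\le C$ and $[g]_{1/2}\le C\lambda^{-1/2}$. We treat $\widehat g$, $f^\perp$ and $(1-\chi_\delta)f$ in turn.

\smallskip\noindent\emph{The cokernel part.}
Put $s=\mathfrak{Q}g$. Then $\|s\|_{C^{1/2}}\le C\theta$ and $\|\nabla s\|_{C^{1/2}}\le C_\theta\lambda^{-1/2}$. We have $D^v\widehat s=0$ and, near $Z$, $|\tilde A-I|_*\le C+C_Tw$. Hence
\[
\big|D_{\tilde A}\widehat s-\widehat{\mathfrak{D}s}\big|_*\le\big((C+C_Tw)\theta+C_\theta w\lambda^{-1/2}\big)(\lambda/w)^3.
\]
For $r\ge\delta$, rescaled elements of $\cK$ and $\cC$ are $O(\lambda^3)$, so changing their cutoff costs $o(1)$ in norm. Thus
\[
\big\|D_{\tilde A}(\chi'\widehat s)-\chi'\widehat g+\chi\widehat{\Xi f}\big\|\le C\theta+o(1).
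\]

\smallskip\noindent\emph{The orthogonal part.}
Take a partition of unity $\varphi_j$ on $Z$, subordinate to balls $B(z_j,\sqrt\delta)$ with bounded overlap. Take cutoffs $\tilde\varphi_j$ equal to $1$ on these balls and supported in their doubles. Over each doubled ball use normal coordinates $z$ centred at $z_j$ and radially parallel frames. Identify $N$ there with part of the flat model by
\[
(z,y)\longmapsto(z/\lambda_{z_j},\,y/\lambda_z).
\]
This matches the fibrewise instantons and the spaces $\cC$. So Lemma \ref{lem:model}, with $\mu=\frac12$, solves the model equation with right hand side $\varphi_jf^\perp$. Let $a_j^\perp$ be the solution, scaled back, and put $a^\perp=\sum\tilde\varphi_ja_j^\perp$. For $r\le4\delta$,
\[
|a^\perp|_*+w|\nabla a^\perp|_*\le C\lambda(\lambda/w)^{1/2}.
\]
In this region $D_{\tilde A}$ differs from the model operator by $O(\sqrt\delta)\nabla+O(C_T)$. Also $|d\tilde\varphi_j|\le C/\sqrt\delta$ and $w\le5\delta$. Hence
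\[
\big\|\chi'(D_{\tilde A}a^\perp-f^\perp)\big\|\le C\sqrt\delta+C_T\delta,
\]
with $C_T$ independent of $\delta$. Fix $\delta$ so that this is at most $\theta$.

\smallskip\noindent\emph{The outer part.}
What remains is $f'=(1-\chi_\delta)f-c(d\chi')a^\perp$. It is supported in $r\ge\delta$, and $|f'|_*\le C_T\lambda^{3/2}$. Let $v$ be its image under the right inverse of $A_t$. By interior estimates $|v|\le C_T\lambda^{3/2}$, with the same bound in $C^{1/2}$ on the tube. On $P'$ we have
\[
D_{\tilde A}\big((1-\chi u)v\big)=(1-\chi u)D_{A_t}v+O(C_T\lambda^2w^{-3})\,v,
\]
where the last term is algebraic in $v$. So $D_{\tilde A}((1-\chi u)v)\equiv f'$, up to an error of norm at most $C_T\lambda^{1/2}$.

The operator $Rf=\chi'(\widehat s+a^\perp)+(1-\chi u)v$ has the required properties at the given $t$. For fixed $\lambda$, the operators $R$ and $\Xi$ built for one value of $t$ serve for all nearby values, and the conditions on them are convex. A partition of unity in $t$ makes them continuous.
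\end{proof}

\subsection{Cancelling the obstructions}

\begin{proof}[Proof of Main Theorem \ref{thm:B}]
By \eqref{eq:Rbound},
\[
\|Q(Rf)-Q(Rf')\|\le\big(C\theta^2+o(1)\big)\big(\|f\|+\|f'\|\big)\|f-f'\|.
\]
Fix $\theta$ small, in terms of $C$ and $C_1$ only. This fixes $W$, $C_\theta$ and $\delta_1$. Next fix $T>2C_1C_\theta$, and with it the family $A_t$. For small $\lambda$, the map $f\mapsto-e'-\cE f-Q(Rf)$ is a contraction of the ball $\|f\|\le2C_1$. Its fixed point $f_t$ is continuous in $t$, and by \eqref{eq:approx},
\[
e(\tilde A+Rf_t)=\chi\,\widehat{\Phi(t)},\qquad\Phi(t)=\lambda^{-1}c_t+t_2-\Xi f_t\ \in\ W.
\]
We have $|\Xi f_t|\le2C_1C_\theta<T$, so $\langle\Phi(t),t_2\rangle>0$ when $|t_2|=T$. When $|t_1|=\delta_1$ we have $\langle c_t,t_1\rangle\ge\delta_1^2/2$, so $\langle\Phi(t),t_1\rangle>0$ for small $\lambda$. Hence the linear homotopy from $\Phi$ to the identity has no zero on the boundary of the parameter domain, and $\Phi$ has a zero $t(\lambda)$.

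Choose $\lambda_i\to0$ so that $t(\lambda_i)$ converges, say to $t_*$. Let $A_i=\tilde A+a$ be the corresponding instantons, where $a=Rf_{t(\lambda_i)}$, and put $A_{\lim}=A_{t_*}$. Here
\[
D_{\tilde A}a+Q(a)\equiv-e(\tilde A),\qquad\|e(\tilde A)\|\le C_T,
\]
since $\Phi(t)=0$. The gauge term is $1-\chi u$ times an element of size $O(\lambda^{3/2})$ in a fixed finite dimensional space. In particular $A_i$ is smooth on $\Omega\setminus S$.

By \eqref{eq:Rbound}, $a\to0$ uniformly away from $Z$, and $\lambda a\to0$ uniformly everywhere. The same holds for $a_0$ and $a_1$. Elliptic estimates, at scale $1$ and at scale $\lambda$, now give (a) and (b). The bubble at $z$ has scale $e^{h_{t_*}(z)}$.

For (c) it remains to work near $Z$. Schauder estimates at scale $w$ give $|\nabla a|\le C_T(\lambda^3w^{-4}+\lambda^{3/2}w^{-3/2})$. With \eqref{eq:curv}, this yields
\[
|F_{A_i}-F^v-F_{A_t}|\le C_T\big(\lambda^2w^{-3}+\lambda^{3/2}w^{-3/2}\big).
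\]
The right hand side tends to zero in $L^2$. Moreover $F_{A_t}\to F_{A_{\lim}}$ uniformly and $F^v\to0$ in $L^1$. Finally $|F^v|^2\rightharpoonup8\pi^2\delta_Z$, because each fibre carries energy $8\pi^2$. This proves (c).
\end{proof}

\appendix

\section{The model operator along a Cayley plane}

\begin{proof}[Proof of Lemma \ref{lem:model}]
Let $\cD=\cD^v+\cD^h$ be the self-adjoint Dirac operator of $I$ on $(\cS^-\oplus\cS^+)\otimes\fg$. Its vertical and horizontal parts anticommute. The $L^2$ kernel of $\cD^v$ on a fibre is $\mathcal{N}=\cK\oplus\cC$, and the fibrewise projection to $\mathcal{N}$ commutes with $\cD$.

Suppose that $(\cD-i\varsigma)a=f$ with $0\le\varsigma\le1$, and that $m_a=\sup w^{1/2}|a|$ and $m_f=\sup w^{1+\mu}|f|$ are finite. For $r\ge1$, the connection $I$ differs from the product connection $\nabla^+$ by $O(w^{-3})$. The untwisted operator has a fundamental solution bounded by $C|x|^{-7}$, uniformly in $\varsigma$. Convolution with $|x|^{-7}$ takes $w^{-1-\nu}$ to $O(w^{-\nu})$ for $0<\nu<3$. Cut off $a$ to the region $r\ge1$ and apply this fundamental solution. By Liouville's theorem we obtain
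\begin{equation}\label{eq:decay}
|a|\le Cm_fw^{-\mu}+Cm_aw^{-5/2}.
\end{equation}

We claim that $m_a\le Cm_f$, uniformly in $\varsigma$, if $a$ is orthogonal to $\mathcal{N}$ on every fibre. Otherwise there is a sequence with $m_a=1$ and $m_f\to0$. By \eqref{eq:decay}, the supremum defining $m_a$ is approached at bounded $r$. After translations in $z$, a subsequence converges to a nonzero solution of $(\cD-i\varsigma)a=0$. It is orthogonal to $\mathcal{N}$ and is $O(w^{-5/2})$, as are its derivatives. So $a(z,\cdot)$ is bounded in $L^2(\R^4)$.

For $\kappa>0$, let $n(z)$ be the squared norm of the spectral projection of $a(z,\cdot)$ to $(\cD^v)^2\ge\kappa$. Since $(\cD^2+\varsigma^2)a=0$, we have $\sum_j\partial_{z_j}^2n\ge2\kappa n$. As $n$ is bounded, it vanishes by the maximum principle. Thus $a(z,\cdot)\in\mathcal{N}$, so $a=0$. This contradiction proves the claim, and with it uniqueness.

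For $\varsigma>0$ the operator $\cD-i\varsigma$ is invertible on $L^2$. It remains so after conjugation by $e^\psi$ with $|d\psi|\le\varsigma/2$, so the kernel of its inverse decays exponentially. Hence there is a solution with $m_a<\infty$. Its projection to $\mathcal{N}$ is a bounded solution of $(\cD^h-i\varsigma)s=0$, and therefore vanishes. By the claim we can let $\varsigma\to0$. The limit has no $\cS^+$-component, by uniqueness. The stated bounds follow from \eqref{eq:decay} and Schauder estimates.
\end{proof}

\end{document}
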